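# Activity of Julia critical points and density of hyperbolicity for non-Archimedean polynomials

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kiwi and Nie proved that a tame polynomial lies in the closure of the tame shift locus exactly when its Julia set consists of classical points. They conjectured that every Julia critical point of every polynomial is active. We extend their theorem to polynomials that are tame only on their Julia set, and show that it suffices to perturb the constant term. We prove their conjecture for all tame polynomials, and for all polynomials over $\mathbb C_p$ with $p$ odd. In particular, hyperbolic polynomials are dense over $\mathbb C_p$ in every degree when $p$ is odd.

## 1. Introduction

Let $K$ be an algebraically closed field of characteristic $0$, complete for a nontrivial non-Archimedean absolute value, with residue characteristic $p\ge0$. When $p=0$, the condition $p\nmid e$ holds for all $e\ge1$. Let $\mathrm{Poly}_d$ be the space of monic centered polynomials of degree $d\ge2$. We write $\mathcal J(f)$ for the Berkovich Julia set, and identify $K$ with the set of classical points.

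A polynomial $f$ is *tame at* a Berkovich point $x$ if $p\nmid\deg_xf$, and *wild at* $x$ otherwise. It is *tame* if it is tame everywhere. All polynomials are tame if $p=0$ or $p>d$, and none is tame if $p\mid d$.

A point *escapes* if its orbit is unbounded. A point $c$ is *recurrent* if it lies in the closure of $\{f^n(c):n\ge1\}$. A non-escaping critical point $c$ of $f$ is *active* if polynomials arbitrarily close to $f$ have escaping critical points arbitrarily close to $c$. The *shift locus* is
$$\mathcal S_d=\{g\in \mathrm{Poly}_d:\ \text{all critical points of $g$ escape, and }\mathcal J(g)\subset K\}.$$
For tame $g$ the second condition follows from the first, so the tame members of $\mathcal S_d$ form the tame shift locus of [KN]. For wild $g$ it does not follow, as $z^p-z$ shows.

### Previous results

Kiwi and Nie [KN, Theorem A and Corollary B] proved that a tame $f$ satisfies $\mathcal J(f)\subset K$ if and only if it lies in the closure of the tame shift locus. They deduced that Julia critical points are active when $f$ is tame *and* $\mathcal J(f)\subset K$, and conjectured that both hypotheses can be dropped. As far as I know, these are the best general results on these questions.

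Earlier, Kiwi [Ki] described the cubic parameter space over Puiseux series. Criteria for stability of Julia sets are given by Benedetto and Lee [BL] and by Roy [Ro].

### New results

**Theorem 1.** *Let $f\in\mathrm{Poly}_d$ be tame at every point of $\mathcal J(f)$. The following are equivalent:*

1. *$\mathcal J(f)\subset K$;*
2. *$f$ lies in the closure of $\mathcal S_d$;*
3. *$f+\lambda\in\mathcal S_d$ for some arbitrarily small $\lambda\in K$.*

If $f$ is tame then so is $f+\lambda$. Thus Theorem 1 contains [KN, Theorem A], and (3) strengthens it even for tame $f$. Section 6 gives wild examples with a Julia critical point in every degree $d\ge3$ divisible by $p$.

Say that $K$ is *of discrete type* if the elements algebraic over some discretely valued subfield are dense in $K$. The field $\mathbb C_p$ is of discrete type.

**Theorem 2.** *Let $f\in\mathrm{Poly}_d$, and let $c\in\mathcal J(f)$ be a critical point. Then $c$ is active in each of the following cases:*

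* *(a) $f$ is tame;*
* *(b) $K$ is of discrete type and $p\ne2$;*
* *(c) $K$ is of discrete type, $p=2$, and the orbit closure of $c$ contains no recurrent critical point;*
* *(d) the orbit closure of $c$ in $K$ is compact and contains no wild critical point.*

Case (a) allows arbitrary bounded Fatou components. Case (b) makes no assumption on $f$.

Call $f$ *hyperbolic* if $\mathcal J(f)$ contains no critical point. For maps defined over a finite extension of $\mathbb Q_p$, Benedetto [B1] showed that this is equivalent to expansion on the Julia points of each finite extension.

**Corollary 3.** *Suppose that $p=0$, or $p>d$, or $K$ is of discrete type with $p\neq2$. Then the hyperbolic polynomials contain an open dense subset of $\mathrm{Poly}_d$.*

The conjecture is not settled here in full. The remaining cases involve recurrent critical points in residue characteristic $2$, or wild polynomials over fields that are not of discrete type.

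### Methods

The proof in [KN] uses analytic removability of $\mathcal J(f)$ and analytic continuation in the basin of a tame map. We use two different arguments.

Section 4 proves a maximum principle for the pushforward of quadratic differentials. The use of this operator for transversality comes from complex dynamics, in work of Thurston, Tsujii, Levin and Epstein; see [LSS].

Section 5 shows that a compact Julia orbit which stays bounded over a closed disk of parameters $f+\lambda$ stays bounded over a larger disk. It needs no tameness away from the orbit.

Section 3 uses the familiar first-entry argument for puzzle pieces. It gives local versions of results of Trucco [Tr, Proposition 7.1] and of [KN, §5.1].

## 2. Preliminaries

The standard facts in this section can be found in [B2]. All polynomials that we iterate are monic of degree $d$. Extension fields are complete and algebraically closed.

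### Disks

A *disk* is a set $D=D(a,s)=\{z:|z-a|\le s\}$ with radius $\operatorname{rad}D=s>0$. Put $f_m=f^{(m)}/m!$. The norm $|f|_D=\max_{m\ge0}|f_m(a)|s^m$ extends multiplicatively to rational functions $h$. As a function of $\log s$, the right slope of $\log|h|_{D(a,s)}$ is the number of zeros minus the number of poles in the disk.

The image $f(D)$ is a disk of radius $\max_{m\ge1}|f_m(a)|s^m$. The degree of $f$ on $D$ is the largest $m$ attaining this maximum. It is $1$ exactly when $f$ is injective on $D$. The preimage of a disk is a finite disjoint union of disks, its *components*, each mapping onto it. For $D\subset D'$,
$$\frac{\operatorname{rad}f(D')}{\operatorname{rad}f(D)}\ge\frac{\operatorname{rad}D'}{\operatorname{rad}D},\qquad\text{with equality if $f$ is injective on }D'. \tag{2.1}$$
If the degree $e$ on $D$ satisfies $p\nmid e$, differentiating the Taylor expansion gives
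$$|f'|_D\operatorname{rad}D=\operatorname{rad}f(D),\qquad f'\text{ has exactly $e-1$ zeros in }D. \tag{2.2}$$

The local degree at a Berkovich point is the eventual degree on disks decreasing to it. So $f$ is tame exactly when no degree on a disk is divisible by $p$. This property survives field extension. Indeed, after a slight increase of $s$ the maximizing index is unique, and the numbers $|f_m(a)|$ can be approximated using points of $K$.

Write $f[x,y]=(f(x)-f(y))/(x-y)$. For any $c$,
$$f[x,y]=\sum_{m\ge1}f_m(c)\sum_{i+j=m-1}(x-c)^i(y-c)^j. \tag{2.3}$$

**Lemma 2.1.** *Suppose $p\nmid e$ and $|f_m(c)|s^m<|f_e(c)|s^e$ for all $m\ge1$ with $m\ne e$. Then $f$ is injective on each disk $D(a,s')$ with $|a-c|=s>s'$.*

*Proof.* For $x,y$ in this disk, the term $m=e$ of (2.3) has absolute value $|f_e(c)|s^{e-1}$, and all other terms are smaller. ∎

Call $D(c,s)$ a *model disk centered at $c$* if the hypothesis of Lemma 2.1 holds with $e=\deg_cf$. It then holds for all smaller $s$ too. Every classical point where $f$ is tame is the center of a model disk. A model disk contains no critical point except possibly its center, and $f$ is injective on each subdisk without critical points. Model disks for $f$ are model disks for $f+\lambda$, over any extension field.

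### Pieces

An *escape radius* is a number $R>1$ exceeding the absolute values of all coefficients of $f$. Then $|f(z)|=|z|^d$ for $|z|\ge R$. Put $P_0=D(0,R)$. The *pieces of level $n$* are the components of $f^{-n}(P_0)$. Each piece of level $n+1$ lies in a piece of level $n$ of strictly larger radius.

A disk is *trapped* if its orbit is bounded, and a point is *trapped* if it lies in a trapped disk. Pieces are untrapped. Images, preimage components and enlargements of untrapped disks are untrapped. No positive iterate maps an untrapped disk into itself.

We use two standard descriptions of the Julia set.

* A point of $K$ lies in $\mathcal J(f)$ if and only if it is neither escaping nor trapped. The radii of the pieces containing it then tend to $0$.
* The points of $\mathcal J(f)$ are the limits of nested sequences of pieces, one of each level. By König's lemma, $\mathcal J(f)\subset K$ if and only if the largest radius of a piece of level $n$ tends to $0$.

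### Generic parameters

For a polyradius $\rho$, let $|\cdot|_\rho$ be the Gauss norm on $K[t_1,\dots,t_k]$. It is multiplicative. For fixed $h\neq 0$, the function $\log|h|_\rho$ is continuous, nondecreasing and convex in $\log\rho$. Also $|h(x)|\le|h|_\rho$ for each point $x$ of the closed polydisk, over any extension field.

Choose an extension $L$ of $(K(t),|\cdot|_\rho)$ with value group $\mathbb R_{>0}$. A monic family $g\in K[t][z]$, viewed as a single polynomial over $L$, is called the *generic member at radius $\rho$*.

**Lemma 2.2.** *Let $a\in K[t]$.*

1. *If $a(0)$ is not trapped at the parameter $t=0$, then $a$ is not trapped for the generic member.*
2. *If $a$ escapes at some parameter in the polydisk, over any extension, then it escapes for the generic member.*
3. *If finitely many such points escape for the generic member, then they all escape at some common $K$-point of the polydisk.*

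*Proof.* A disk $D(a,s)$ is trapped exactly when the numbers $|(g^n)_m(a)|s^m$ are bounded. So (1) and (2) follow from $|h(x)|\le|h|_\rho$.

For (3), let $R$ be an escape radius of the generic member. Choose $n$ with $|g^n(a)|_\rho>R$ for each of the given points. Decrease $\rho$ slightly so that its entries lie in $|K^\times|$. Since the residue field is infinite, these finitely many polynomials attain their Gauss norms at a common $K$-point. ∎

Similar observations are used in [KN, §5.2].

Given a factorization $f'=d\prod_{i=1}^k(z-c_i)^{m_i}$, we use the family
$$g(z)=f(0)+\lambda+d\int_0^z\prod_{i=1}^k(u-\gamma_i)^{m_i}\,du,\qquad\gamma_i=c_i+t_i. \tag{2.4}$$
For small parameters, $g$ is conjugate by a small translation to a member of $\mathrm{Poly}_d$ close to $f$. Lemma 2.2 therefore gives:

$(*)$ *If $c_1\in\mathcal J(f)$ is not active, then $\gamma_1$ is a Julia point of the generic member of (2.4) at every sufficiently small polyradius.*

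## 3. Shrinking of pullbacks

Let $U$ be a union of pieces of one level $N$. Call $U$ *good* if $f$ is injective on every untrapped disk in $U$ that contains no critical point. A union of pieces, each contained in a model disk, is good. If $f$ is tame, then $P_0$ is good by (2.2).

Let $D\subset P_0$ be an untrapped disk. A *$U$-pullback* of $D$ is a disk $E$ such that, for some $n\ge0$, we have $f^n(E)=D$ and $f^j(E)\subset U$ for $0\le j<n$. Define
$$w(D)=\sup\{\operatorname{rad}E:\ E\text{ is a $U$-pullback of }D\}>0.$$

**Lemma 3.1.** *Let $U$ be a good union of $k$ pieces, and put $\Delta=d^{d-1+k}$. For untrapped disks in $P_0$:*

* *(W1) $w(D)\le R(\operatorname{rad}D/R)^{1/\Delta}$.*
* *(W2) If $D\subset U$ and $f(D)\subset P_0$, then $w(D)\le w(f(D))$.*
* *(W3) If $D\subset D'\subset U$, then $w(D)\le w(D')\le w(D)\operatorname{rad}D'/\operatorname{rad}D$.*

*Proof.* (W1) Let $E$ be a $U$-pullback of $D$. For $\operatorname{rad}D\le s\le R$, let $D_s\supset D$ be the disk of radius $s$. Let $n(s)\ge0$ be least with $f^{n(s)}(E)\subset D_s$. Let $E_s$ be the component of $f^{-n(s)}(D_s)$ containing $E$. The function $n(s)$ is nonincreasing and takes finitely many values.

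The disks $f^j(E_s)$, $0\le j<n(s)$, are pairwise disjoint. Indeed, for $i<j$, an inclusion $f^i(E_s)\subset f^j(E_s)$ contradicts the minimality of $n(s)$, and the reverse inclusion traps them.

All these disks meet $U$. So each one on which $f$ is not injective contains a critical point or a piece of $U$. Hence $f^{n(s)}$ has degree at most $\Delta$ on $E_s$.

If $s<s'$, then $E_s\subset E_{s'}$. Otherwise $E_{s'}\subset E_s$, which gives the impossible inclusion $f^{n(s)-n(s')}(D_{s'})\subset D_s\subsetneq D_{s'}$.

Thus $\log\operatorname{rad}E_s$ is nondecreasing in $\log s$, with slopes at least $1/\Delta$ on each interval where $n(s)$ is constant. Since $E\subset E_s\subset P_0$, we get $\log(R/\operatorname{rad}E)\ge\Delta^{-1}\log(R/\operatorname{rad}D)$.

(W2) Every $U$-pullback of $D$ is a $U$-pullback of $f(D)$.

(W3) Let $E$ be a $U$-pullback of $D$ under $f^n$, and let $E'$ be the component of $f^{-n}(D')$ containing it. Each $f^j(E')$ with $j<n$ lies in a piece of level $N$ and meets $U$, so it lies in $U$. This gives the first inequality. Conversely, each $U$-pullback of $D'$ contains a $U$-pullback of $D$, and (2.1) gives the second. ∎

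**Lemma 3.2.** *Suppose that $U$ is good and contains no trapped critical point. Then the radii of the pieces $P$ of level $N+n$ with $P,f(P),\dots,f^n(P)\subset U$ tend to $0$ uniformly as $n\to\infty$.*

*Proof.* Suppose $\operatorname{rad}P\ge\varepsilon$. By (W1), $\operatorname{rad}f^j(P)\ge\varepsilon':=R(\varepsilon/R)^\Delta$ for $j\le n$. Choose $M\ge N$ so that no piece of level $M$ in $U$ with radius at least $\varepsilon'$ contains a critical point. Let $\tau<1$ bound the ratio between the radius of a piece of level $M+1$ and that of its parent.

Let $P_m$ be the piece of level $m$ containing $P$. For $M\le m<N+n$, the map $f^{m-M}$ is injective on $P_m$. So $\operatorname{rad}P_{m+1}\le\tau\operatorname{rad}P_m$ by (2.1). Hence $\varepsilon\le R\tau^{N+n-M}$, which bounds $n$. ∎

**Lemma 3.3.** *Suppose that $f$ is tame at every point of $\mathcal J(f)$, and let $\varepsilon>0$. For all $g$ sufficiently close to $f$, every piece of $f$ with radius at least $\varepsilon$ lies in a piece of $g$ of the same level.*

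*Proof.* We first show that some $f^{-N}(P_0)$ is good. Otherwise König's lemma gives nested pieces $P_n$, none of which is good. They converge to a Julia point. So for $n\ge n_0$ the degree of $f$ on $P_n$ is a constant $e\ge2$ with $p\nmid e$.

By (2.2), some critical point $c$ lies in every $P_n$. Write $P_n=D(c,s_n)$ with $s_n\downarrow s_\infty$. The hypothesis of Lemma 2.1 holds for $s_\infty<s<s_{n_0}$. An untrapped disk in $P_{n_0+1}$ that omits $c$ lies on a circle $|z-c|=s$ in this range. So $P_{n_0+1}$ is good, a contradiction.

By (W1), there is now $\varepsilon'>0$ with the following property. If $P$ has level $n$ and radius at least $\varepsilon$, then all $f^j(P)$ with $j\le n$ have radius at least $\varepsilon'$. If $|g-f|_{P_0}<\varepsilon'$, then $g(f^j(P))\subset f^{j+1}(P)$ for $j<n$. Hence $g^n(P)\subset P_0$. ∎

In particular, under this hypothesis a trapped critical point is never active. With Theorem 2(a), it follows that a non-escaping critical point of a tame polynomial is active *if and only if* it lies in the Julia set.

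## 4. Tame polynomials

In §§4.1–4.2, $g$ is a tame polynomial over a field with value group $\mathbb R_{>0}$. We use the weight $w$ for $U=P_0$, so $\Delta=d^d$.

### 4.1. A maximum principle

For a rational function $Q$, put
$$g_*Q(y)=\sum_{g(z)=y}\frac{Q(z)}{g'(z)^2},\qquad\|Q\|_D=|Q|_D(\operatorname{rad}D)^2.$$
Then
$$\|g_*Q\|_D\le\max_{D'}\|Q\|_{D'}, \tag{4.1}$$
where $D'$ runs over the components of $g^{-1}(D)$. To see this, choose $y\in D$ outside a suitable finite union of residue classes. Then $|g_*Q(y)|=|g_*Q|_D$, and $|Q(z)/g'(z)^2|=|Q/g'^2|_{D'}$ at each preimage $z\in D'$. Now apply (2.2).

**Lemma 4.1.** *Suppose that $Q$ has at least one finite pole, and that its finite poles are simple, lie in $P_0$, and escape. If $\|Q-g_*Q\|_D\le C\operatorname{rad}D$ for all disks $D$, then $\|Q\|_D\le Cw(D)$ for all untrapped $D\subset P_0$.*

*Proof.* Put $\Phi(D)=\|Q\|_D/w(D)$. By (W3), as a disk grows inside $P_0$, the function $\Phi$ is continuous. It is strictly increasing while the disk contains no pole, and nondecreasing while it contains exactly one.

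The disks in $P_0$ containing at least two poles, together with $P_0$, form a finite union of compact segments. So $\Phi$ attains its maximum, and every maximizing disk contains a pole.

Suppose the maximum exceeds $C$, and let $D$ be a maximizer. Since $w(D)\ge\operatorname{rad}D$, we have $\|g_*Q\|_D=\|Q\|_D$. By (4.1) and (W2), some component of $g^{-1}(D)$ is also a maximizer. Hence every $g^{-n}(P_0)$ contains a pole. This is impossible, because the poles escape. ∎

### 4.2. An estimate for escaping critical orbits

Let $\gamma_1,\dots,\gamma_k$ be the distinct critical points of $g$. Let $m_i$ be their multiplicities as zeros of $g'$, and put $v_i=g(\gamma_i)$. Let $\pi_i$ be the principal part of $1/g'$ at $\gamma_i$, and put $u_i=g'\pi_i$. This is a polynomial of degree at most $d-2$. Modulo $(z-\gamma_j)^{m_j}$, it equals $1$ if $j=i$ and $0$ otherwise.

Put $a_n=g^n(\gamma_1)$ and
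$$\delta_{i,n}=\sum_{j=0}^{n-1}(g^{n-j-1})'(a_{j+1})\,u_i(a_j).$$

**Proposition 4.2.** *Suppose that $\gamma_1$ escapes and that no $a_n$ with $n\ge1$ is critical. Let $n_0\ge1$ be least with $|a_{n_0}|>R$. Suppose $|\delta_{i,n}|\le C$ for all $i$ and all $n\le n_0$, where $C\ge1$. Then there is $\varepsilon>0$, depending only on $d,R,C$, such that*
$$g^{n-1}(D(a_1,\varepsilon))\subset P_0\qquad(1\le n<n_0).$$

*Proof.* We may assume $n_0>1$. For a noncritical point $a$, the residue theorem applied to $dz/\big((z-a)g'(z)(y-g(z))\big)$ gives
$$g_*\Big(\frac1{z-a}\Big)(y)=\frac1{g'(a)}\Big(\frac1{y-g(a)}-\sum_i\frac{u_i(a)}{y-v_i}\Big).$$
Here the residue at $\gamma_i$ is $-\pi_i(a)/(y-v_i)$, because $g-v_i$ vanishes there to order $m_i+1$.

For $2\le n\le n_0$, put
$$Q_n(z)=\sum_{j=1}^{n-1}\frac{(g^{n-j})'(a_j)}{z-a_j}.$$
Since $a_1=v_1$, the formula telescopes to
$$Q_n-g_*Q_n=\sum_i\frac{\delta_{i,n}}{z-v_i}-\frac1{z-a_n}.$$
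As $|z-b|_D\ge\operatorname{rad}D$ for every $b$, Lemma 4.1 applies to $Q_n$.

Let $B_j$ be the largest open disk about $a_j$ consisting of escaping points, and let $\sigma_j$ be its radius. By maximality, $g(B_j)=B_{j+1}$. The $B_j$ are pairwise disjoint: two that met would coincide, and their orbit would be bounded. Non-escaping points exist and lie in $P_0$. So $B_j\subset P_0$ for $1\le j<n_0$, while $\sigma_{n_0}>R$.

For $1\le j<n$, the function $(z-a_j)Q_n$ has no pole in $B_j$. Hence $\|Q_n\|_{D(a_j,s)}\ge|(g^{n-j})'(a_j)|s$ for $s<\sigma_j$. Lemma 4.1 and (W1) give
$$|(g^{n-j})'(a_j)|\,\sigma_j\le CR(\sigma_j/R)^{1/\Delta}.$$
If $B_j,\dots,B_{n-1}$ contain no critical point, the left side equals $\sigma_n$. In all cases $\sigma_{j+1}\le R^{d-1}\sigma_j$ for $1\le j<n_0$.

At most $d-1$ of the $B_j$ contain critical points. We can therefore pass from the index $1$ to the index $n_0$ in at most $2d$ steps $j\to n$, each satisfying
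$$\sigma_n/R\le C'(\sigma_j/R)^{1/\Delta},\qquad C'=\max(C,R^{d-1}).$$
Since $\sigma_{n_0}>R$, we obtain $\sigma_1>\varepsilon$ for some $\varepsilon=\varepsilon(d,R,C)>0$. Then $g^{n-1}(D(a_1,\varepsilon))\subset B_n\subset P_0$ for $n<n_0$. ∎

### 4.3. Proof of Theorem 2(a)

Suppose that $c=c_1$ is not active. Use the family (2.4) with distinct $c_i$. Give each $t_i$ a small radius $\rho$, and give $\lambda$ a variable radius $r\ge\rho$. Write $|\cdot|_r$ for the resulting Gauss norm.

*The generic member is tame for all $r$, if $\rho$ is small.* Choose $s$ so that all $D(c_i,s)$ are model disks, and put $s_0=|d!|s$. For small $\rho$, the disks $D(\gamma_i,s)$ are model disks for $g$. Consider a disk $D=D(a,s')$.

* If $D$ lies in one of these model disks, the degree of $g$ on $D$ is $1$ or $m_i+1$.
* If $s'<s_0$ and $D$ is outside them, the factorization of $g'$ gives $|m\,g_m(a)|\le|g'(a)|s^{1-m}$. So the degree is $1$.
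* If $s'\ge s_0$, the factorizations give $|g'-f'|_D\le(\rho/s_0)|f'|_D$. When $\rho<|d!|s_0$, it follows that $|g_m(a)-f_m(a)|s'^m<\operatorname{rad}f(D)$ for all $m\ge1$. So $g$ and $f$ have the same degree on $D$.

Fix $\rho$ small enough for this and for $(*)$.

*The numbers $\delta_{i,n}$ are parameter derivatives.* The polynomials $\partial g'/\partial t_j=-m_jg'/(z-\gamma_j)$ form a basis for the polynomials of degree at most $d-2$ divisible by $\prod_j(z-\gamma_j)^{m_j-1}$. Each $u_i'$ lies in this space. So there is a derivation
$$\partial_i=u_i(0)\frac{\partial}{\partial\lambda}+\sum_jb_{ij}\frac{\partial}{\partial t_j},$$
with coefficients in $K(t_1,\dots,t_k)$, such that $\partial_ig=u_i$. The chain rule and $g'(a_0)=0$ give $\partial_ia_n=\delta_{i,n}$ for $n\ge1$. The coefficients of $\partial_i$ do not involve $\lambda$. Hence
$$|\delta_{i,n}|_r\le C_0|a_n|_r\qquad(r\ge\rho),$$
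with $C_0\ge1$ independent of $r$ and $n$.

*Conclusion.* For $n\ge1$, the polynomial $a_n$ is monic of degree $d^{n-1}$ in $\lambda$, so it is not critical. For large $r$ we have $|a_n|_r=r^{d^{n-1}}$ for all $n\ge1$. Let $r_*\in[\rho,\infty)$ be the supremum of the radii at which $\gamma_1$ does not escape.

Fix an escape radius $R$ valid for all $r\le r_*+1$. By continuity, $\gamma_1$ does not escape at $r_*$, so $|a_n|_{r_*}<R$ for all $n$.

For $r_*<r\le r_*+1$, Proposition 4.2 applies with $C=C_0R^d$, so its $\varepsilon$ is independent of $r$. Moreover $n_0\to\infty$ as $r\downarrow r_*$. For fixed $n$, the inclusion $g^{n-1}(D(a_1,\varepsilon))\subset P_0$ is a finite set of non-strict inequalities on Gauss norms. It therefore holds at $r_*$.

Thus $a_1$ is trapped for the generic member at $r_*$. Since $f(c)\in\mathcal J(f)$, this contradicts Lemma 2.2(1). ∎

## 5. Compact orbits in the family $f+\lambda$

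Now $f$ is an arbitrary monic polynomial. Let $A_r$ be the completion of $K[\lambda]$ for $|\cdot|_r$, and put $F(h)=f(h)+\lambda$. We regard critical points of $f$ as constant elements of $A_r$. They are the only solutions of $f'(h)=0$ in this domain.

**Proposition 5.1.** *Let $a\in\mathcal J(f)\cap K$ and $a_n=F^n(a)\in K[\lambda]$. Suppose that $\{a_n\}$ is totally bounded in $A_{r_0}$ for some $r_0>0$. Then the closure of the $f$-orbit of $a$ contains a wild recurrent critical point.*

*Proof.* Suppose it does not. For $n\ge1$, the polynomial $a_n$ has degree $d^{n-1}$, so these polynomials are distinct and nonconstant.

Let $r_*$ be the supremum of the radii $r$ for which $\sup_n|a_n|_r<\infty$. As in §4.3, $r_0\le r_*<\infty$. If $R>r_*+1$ is an escape radius for $f$, then $|a_n|_{r_*}\le R$ for all $n$. After a preliminary reduction, we show that the orbit is bounded at a radius greater than $r_*$.

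**Step 0. Reduction to tame critical points.** Let $X(a)$ be the closure of $\{a_n:n\ge1\}$ in $A_{r_0}$. A critical point $c\in X(a)$ satisfies all our assumptions on $a$, and $X(c)\subset X(a)$. If such points exist, replace $a$ by one for which $X(c)$ contains the fewest critical points, and redefine $r_*$ and $R$ accordingly.

By minimality, every critical $c\in X(a)$ now lies in $X(c)$. Evaluating at $\lambda=0$ shows that $c$ is recurrent. So every critical point in $X(a)$ is tame.

**Step 1. No collisions.** We claim that *if $\{a_n\}$ is totally bounded in $A_r$, then $a_i-a_j$ has no zero in $|\lambda|\le r$ for $1\le i<j$.*

Suppose $a_i(\lambda_0)=a_j(\lambda_0)=b$. Put $G=F^{j-i}$ and $x_m=G^m(a_i)$. Let $Y$ be the compact closure of $\{x_m\}$ in $A_r$. Every element of $Y$ takes the value $b$ at $\lambda_0$. Write
$$G(x)-G(y)=(x-y)\Psi(\lambda,x,y)$$
with $\Psi$ a polynomial. Then $\mu=\Psi(\lambda_0,b,b)$ is the derivative of $(f+\lambda_0)^{j-i}$ at $b$.

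Let $\ell$ be the order of $x_1-x_0$ at $\lambda_0$. The $\ell$-th Taylor coefficient of $x_{m+1}-x_m$ at $\lambda_0$ is $\mu^m$ times that of $x_1-x_0$. These coefficients are bounded, so $|\mu|\le1$.

Let $|\cdot|'$ be the Gauss norm of a sufficiently small disk about $\lambda_0$. By the Schwarz lemma, $|x-b|'$ is uniformly small on $Y$. So $G$ is Lipschitz on $(Y,|\cdot|')$ with constant $\max(|\mu|,1/2)$. By compactness, $|\cdot|'$ and $|\cdot|_r$ are uniformly equivalent on $Y$. Hence the iterates of $G$, and therefore those of $F$, are uniformly equicontinuous on $Y$ for $|\cdot|_r$.

Let $Z$ be the closure of $\{a_n:n\ge i\}$ in $A_r$. Suppose that $Z$ contains a critical point $c$. Then $c$ belongs to the cycle of $b$ under $f+\lambda_0$, so $\mu=0$. Thus $G$ is a strict contraction and $(x_m)$ converges. So $Z$ consists of the nonconstant $a_n$ and one cycle of $F$. This makes $c$ periodic under $F$, which is impossible because $F^n(c)$ is nonconstant for $n\ge1$.

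So $Z$ contains no critical point. View it as a compact subset of the field of the generic member. There is $\varepsilon>0$ such that $F$ is injective on $D(x,\varepsilon)$ for all $x\in Z$. By equicontinuity, there are distinct $x_m,x_{m'}$ whose orbits stay within $\varepsilon$ of each other. By (2.1), the smallest disk containing these two points is trapped. This contradicts Lemma 2.2(1) and proves the claim.

**Step 2. Compactness at $r_*$.** By logarithmic convexity of Gauss norms, $\{a_n\}$ is totally bounded in $A_r$ for every $r<r_*$. Step 1 gives
$$|a_i-a_j|_r=|a_i(0)-a_j(0)|\qquad(i,j\ge1)$$
for these $r$, and then for $r=r_*$ by continuity. So the orbit is totally bounded in $A=A_{r_*}$, with the same closure $X=X(a)$. Step 1 therefore applies at $r_*$ too.

Write $|\cdot|$ for $|\cdot|_{r_*}$. An element $h\in A$ is a unit exactly when $|h-h(0)|<|h(0)|$. The units form an open and closed subset of $A\setminus\{0\}$. Hence:

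(i) For distinct $x,y\in X$, the difference $x-y$ is a unit. In particular $|x-y|=|x(0)-y(0)|$.

For $i\ne j$, the element $f[a_i,a_j]$ divides $a_{i+1}-a_{j+1}$, so it is a unit. Passing to limits, $f'(x)$ is a unit at each non-isolated, noncritical $x\in X$, and therefore near such a point. Near a critical point $c\in X$, the element $f'(x)$ is a unit times a power of $x-c$, so it is a unit for $x\ne c$.

By compactness, only finitely many noncritical $x\in X$ have $f'(x)$ a non-unit, and these are isolated. Replace $X$ by the closure of a tail of the orbit. We then also have:

(ii) For each $x\in X$, either $f'(x)$ is a unit or $x$ is a tame critical point.

The set $X_0=\{x(0):x\in X\}$ is a compact forward invariant subset of $\mathcal J(f)\cap K$. By (ii), $f$ is tame at each of its points. For large $N$, every piece of level $N$ meeting $X_0$ lies in a model disk centered at a point of $X_0$. The union $U$ of these pieces is good. Let $w$ be its weight.

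**Step 3. Constants.** Let $C\ge1$ be a Lipschitz constant for the polynomial $f[x,y]$ on the ball of radius $2R$, valid in every ultrametric normed $K$-algebra.

Choose $\varepsilon_1<1$ smaller than the radii of the pieces of $U$ and the distances between distinct critical points. Require also that, for each critical $c\in X$ of local degree $e$,
$$|f_m(c)|\varepsilon_1^{m-e}\le\tfrac12|f_e(c)|\qquad(m>e).$$
Put $X_c=\{x\in X:|x-c|\le\varepsilon_1\}$ and $X'=X\setminus\bigcup_cX_c$. The set $X'$ is compact. Choose $0<\varepsilon_2\le\varepsilon_1$ with $C\varepsilon_2\le\frac12|f'(x)|$ on $X'$.

Choose a finite $(\varepsilon_2/2)$-net $S\subset X$ consisting of orbit points. Consider the finitely many *polynomials*
$$h=\xi-\xi'\quad(\xi\ne\xi'\text{ in }S),\qquad h=f'(\xi)\quad(\xi\in S\cap X').$$
They are units of $A$. So there are $r'>r_*$ and $\theta\in[\frac12,1)$ such that $|h/h(0)-1|_{r'}\le\theta$ for all of them, and $|\xi|_{r'}\le2R$ for all $\xi\in S$.

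**Step 4. A self-improving estimate.** Fix $\ell\ge1$ and $r\in[r_*,r']$. On power series $h=\sum h_j\lambda^j$, use the submultiplicative seminorm
$$\|h\|=\max_{j\le\ell}|h_j|r^j.$$
When $h(0)\ne0$, put $\nu(h)=\|h/h(0)-1\|$. For series with $\nu\le1$, the following rules hold.

* $\nu(h\tilde h^{\pm1})\le\max(\nu(h),\nu(\tilde h))$.
* $\nu(h^e)=\nu(h)$ if $p\nmid e$, because the coefficients $\binom{1/e}{j}$ have absolute value at most $1$.
* $\nu(h+k)\le\max(\nu(h),\frac12)$ for any series $k$ with $\|k\|\le\frac12|h(0)|$.

Write $\nu(x,y)=\nu(x-y)$ for distinct $x,y\in X$.

*Claim: if $\nu(x,y)\le1$ for all pairs, then $\nu(x,y)\le\theta$ for all pairs.*

The hypothesis gives $\|x-y\|=|x-y|$ and $\|x\|\le2R$ on $X$. Up to exchanging $x$ and $y$, each pair falls under at least one of five cases.

**(A)** $|x-y|>\varepsilon_2$. Approximating $x$ and $y$ by points of $S$ gives $\nu(x,y)\le\theta$.

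**(B)** $|x-y|\le\varepsilon_2$ and $x,y\in X'$. For a nearby $\xi\in S\cap X'$ we have $\|f[x,y]-f'(\xi)\|\le C\varepsilon_2$. So $\nu(f[x,y])\le\theta$. Since $Fx-Fy=(x-y)f[x,y]$,
$$\nu(x,y)\le\max(\theta,\nu(Fx,Fy)).$$

**(C)** $y=c$ is critical and $x\in X_c$. Then $Fx-Fc=f_e(c)(x-c)^e(1+k)$ with $\|k\|\le\frac12$. Since $p\nmid e$,
$$\nu(x,c)\le\max(\theta,\nu(Fx,Fc)).$$

**(D)** $x,y\in X_c$ and $|x-y|<|x-c|=|y-c|=s$. Consider the term $m=e$ of (2.3). Its constant coefficient, and that of each of its $e$ summands, has absolute value $|f_e(c)|s^{e-1}$. The other terms have seminorm at most half of this. So $\nu(f[x,y])\le\max(\frac12,\nu(x,c),\nu(y,c))$, and
$$\nu(x,y)\le\max(\theta,\nu(Fx,Fy),\nu(x,c),\nu(y,c)).$$

**(E)** $x,y\in X_c$ and $0<|y-c|\le|x-c|=|x-y|$. Put $\tau=|y-c|/|x-c|$. From $x-y=(x-c)-(y-c)$,
$$\nu(x,y)\le\max(\nu(x,c),\tau\,\nu(y,c)).$$

Let $D_{xy}=D(x(0),|x-y|)\subset K$. This is an untrapped disk in $P_0$. It lies in $U$ in cases (B)–(E). In cases (B), (C) and (D) we have $f(D_{xy})=D_{Fx,Fy}$. This follows from injectivity in (B) and (D), and from the choice of $\varepsilon_1$ in (C).

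Define
$$\Phi(x,y)=\max(\nu(x,y)-\theta,0)\;w(D_{xy})^{1/2}.$$
This function is continuous off the diagonal of $X\times X$. By (W1), it tends to $0$ uniformly near the diagonal. If the claim fails, $\Phi$ therefore attains a positive maximum.

We show that for each maximizing pair $(x,y)$ there is a maximizing pair whose disk contains $f(D_{xy})$.

* Case (A) cannot occur.
* In cases (B) and (C), the pair $(Fx,Fy)$ is maximizing by (W2).
* In case (D), one of $(Fx,Fy)$, $(x,c)$, $(y,c)$ is maximizing by (W2) and (W3). The last two have disks containing $D_{xy}$, and case (C) applies to them.
* In case (E), either $(x,c)$ is maximizing or $\nu(x,y)\le\tau\nu(y,c)$. In the latter event (W3) gives $\Phi(x,y)\le\tau^{1/2}\Phi(y,c)$, so $\tau=1$ and $(y,c)$ is maximizing. Either way we have a maximizing pair with disk $D_{xy}$ to which case (C) applies.

Iterating gives $f^n(D_{xy})\subset P_0$ for all $n$. But $D_{xy}$ is untrapped. This proves the claim.

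**Step 5. Continuation.** For fixed $\ell$, let $H(r)$ be the supremum of $\nu(x,y)$ over all pairs. By (i), $H(r_*)\le1$. Also $H(r_2)\le(r_2/r_1)^\ell H(r_1)$ for $r_1\le r_2$.

By the claim, $H(r)\le1$ implies $H(r)\le\theta$ for $r\in[r_*,r']$. Increasing $r$ repeatedly by a factor of at most $\theta^{-1/\ell}$, we reach $H(r')\le1$.

The radius $r'$ does not depend on $\ell$. Letting $\ell\to\infty$ gives $|a_n|_{r'}\le2R$ for all large $n$. This contradicts the definition of $r_*$. ∎

**Corollary 5.2.** *Let $a\in\mathcal J(f)\cap K$. Suppose that its orbit closure $X_0\subset K$ is compact and contains no wild critical point. Then $a$ escapes for the generic member of $f+\lambda$ at every radius.*

*Proof.* Suppose that $|a_n|_r$ is bounded for some $r$. Let $U$ be the union of the pieces of level $N$ meeting $X_0$. Take $N$ so large that each of them lies in a model disk centered at a point of $X_0$.

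At a sufficiently small radius $r_0$, the generic member $F$ has the same pieces of level at most $N$ as $f$. So $U$ is good for $F$. The critical points in $U$ lie in $X_0$, so they are not trapped for $F$, by Lemma 2.2(1).

The Schwarz lemma bounds $|a_n-a_n(0)|_{r_0}$ by a constant times $r_0$, uniformly in $n$. So for small $r_0$ the whole orbit lies in $U$. By Lemma 3.2, it is covered by finitely many disks of arbitrarily small radius. Proposition 5.1 now gives a wild critical point in $X_0$, a contradiction. ∎

## 6. Proofs of the remaining statements

**Proof of Theorem 1.** Clearly (3) implies (2).

Suppose (1) fails. Then, for some $\varepsilon>0$, there are pieces of radius at least $\varepsilon$ at every level. By Lemma 3.3, the same holds for every $g$ near $f$. So $\mathcal J(g)\not\subset K$ for these $g$, and (2) fails.

Suppose (1) holds. Then $\mathcal J(f)$ is compact in $K$ and there are no trapped points. For large $N$, every piece of level $N$ lies in a model disk. For small $r$ and $|\lambda|\le r$, these are also the pieces of level $N$ of $f+\lambda$. So their union is good for $f+\lambda$.

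Every critical point escapes for the generic member at radius $r$. For Julia critical points this is Corollary 5.2, and for the others it is Lemma 2.2(2). By Lemma 2.2(3), they all escape for some $\lambda\in K$ with $|\lambda|\le r$. Lemma 3.2 then gives $\mathcal J(f+\lambda)\subset K$. This proves (3). ∎

**Proof of Theorem 2.** Case (a) was proved in §4.3. Case (d) follows from Corollary 5.2 and Lemma 2.2(3).

For (b) and (c) we use the following fact: *the classical Julia points lying in a discretely valued subfield form a totally bounded set.* (For related compactness results see [Tr] and [FG].)

Suppose instead that $T$ is an infinite $\varepsilon$-separated set of such points. Choose nested pieces $P_n$ with $T\cap P_n$ infinite. By discreteness, the diameters of $T\cap P_n$ equal a constant $s\ge\varepsilon$ for $n\ge n_0$. For $x\in T\cap P_{n_0}$, the disk $D(x,s)$ then lies in every $P_n$. So $x$ is trapped, a contradiction.

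Now let $K_0\subset K$ be discretely valued with dense algebraic closure, and suppose that $c=c_1$ is not active. Use (2.4) with $k=d-1$ and all $m_i=1$, repeating the $c_i$ according to multiplicity. Give all parameters the same small radius $\rho\in|K_0^\times|$. Let $g\in L[z]$ be the generic member. Its critical points $\gamma_i$ are distinct, so they all have local degree $2$. By $(*)$, $\gamma_1\in\mathcal J(g)$.

In the coordinates $(\gamma_1,\dots,\gamma_{d-1},g(0))$, the parameter polydisk has a center defined over a finite extension $K_1$ of $K_0$. A Gauss norm does not depend on the choice of center. So the subfield
$$L_1=K_1(\gamma_1,\dots,\gamma_{d-1},g(0))\subset L$$
is discretely valued.

Consider the family $g+\eta$ over $L$, with the new parameter $\eta$ of radius $\rho$. Its generic member corresponds to a point of the original polydisk, over an extension field. By Lemma 2.2(1) and (2), $\gamma_1$ is a Julia point of this generic member. Its orbit lies in the discretely valued field $L_1(\eta)$, so it is totally bounded.

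Apply Proposition 5.1 to $g$ over $L$. Some wild recurrent critical point $\gamma_j$ lies in the closure of the $g$-orbit of $\gamma_1$. Its local degree is $2$, so $p=2$. This proves (b).

Finally, specialize all parameters to $0$, using $|h(0)|\le|h|_\rho$. This shows that $c_j$ is recurrent for $f$ and lies in the orbit closure of $c$. This proves (c). ∎

**Proof of Corollary 3.** Count the escaping critical points with multiplicity. This is a bounded, integer-valued, lower semicontinuous function on $\mathrm{Poly}_d$. It is therefore locally constant on an open dense set. At a point $f$ of this set, no non-escaping critical point is active. By Theorem 2(a) or (b), $f$ has no Julia critical point. ∎

**Example.** Suppose $p\mid d$, $d\ge3$ and $|\alpha|>1$. Let $f(z)=\alpha z(z-1)^{d-1}$, which is affinely conjugate to a member of $\mathrm{Poly}_d$. Points with $|z|>1$ escape, including the critical point $1/d$. The other critical point, $1$, has local degree $d-1$ and maps to the repelling fixed point $0$.

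All sufficiently deep pieces lie in the model disks $D(0,|\alpha|^{-1})$ and $D(1,|\alpha|^{-1/(d-1)})$. So $\mathcal J(f)\subset K$ by Lemma 3.2. Theorem 1 places $f$ on the boundary of $\mathcal S_d$, although no polynomial of degree $d$ is tame.
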